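# Dupin hypersurfaces with constant Lie curvatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a connected proper Dupin hypersurface with at least three principal curvatures and constant Lie curvatures is Lie equivalent to an isoparametric hypersurface of the sphere, provided that it is compact or irreducible. This proves the conjecture of Cecil, Chi and Jensen on compact Dupin hypersurfaces. It also proves the local conjecture of Cecil and Jensen, and extends it from four to any number of principal curvatures.

## 1. Introduction

A hypersurface of $S^n$ or $\mathbb R^n$ is *proper Dupin* if the number $g$ of distinct principal curvatures is constant and each is constant along its own principal foliation. This property is invariant under Lie sphere transformations. So are the *Lie curvatures*, the cross-ratios of the principal curvatures. A proper Dupin hypersurface is *reducible* if it is locally Lie equivalent to one obtained by Pinkall's tube, cylinder or rotation constructions [P].

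A central problem is to decide which proper Dupin hypersurfaces are Lie equivalent to isoparametric ones. For $g=3$ this holds for the compact ones (Miyaoka [M1]) and for the irreducible ones (Cecil–Jensen [CJ1]). Both statements fail for larger $g$. Pinkall–Thorbergsson [PT] and Miyaoka–Ozawa [MO] found compact examples with nonconstant Lie curvatures. Dajczer, Florit and Tojeiro [DFT] found further irreducible examples. Theirs are *weakly reducible*, meaning that some principal distribution has integrable orthogonal complement.

Constancy of the Lie curvatures is an obvious necessary condition. Two conjectures assert that it is sufficient.

**Global conjecture** (Cecil–Chi–Jensen [CCJ2]). A compact connected proper Dupin hypersurface with $g=4$ or $6$ and constant Lie curvatures is Lie equivalent to an isoparametric hypersurface.

**Local conjecture** (Cecil–Jensen [CJ2], as stated in [CCJ1]). An irreducible connected proper Dupin hypersurface with $g=4$ and constant Lie curvature has multiplicities that agree in pairs, and is Lie equivalent to an isoparametric hypersurface.

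The best previous results known to us are the following; see also the recent survey [C2].

- Miyaoka [M2, M3] proved the global conjecture under additional hypotheses on how the leaves of the principal foliations intersect. In [M4] she proved it for hypersurfaces of constant mean curvature.
- Cecil, Chi and Jensen [CCJ1], extending [CJ2], treated $g=4$ with multiplicities $m,m,1,1$. In this case they proved the global conjecture. They also proved the local one when the Lie curvature is $-1$.
- Li, Qing and Wang [LQW] obtained classifications under the stronger hypothesis of constant Möbius curvatures or constant Laguerre curvatures.

We prove both conjectures in full.

**Theorem.** *Let $M$ be a connected immersed proper Dupin hypersurface of $S^n$ or $\mathbb R^n$, or more generally a connected proper Dupin Legendre submanifold, with $g\ge3$ and constant Lie curvatures. Suppose that $M$ is compact or irreducible. Then $M$ is Lie equivalent to an immersed hypersurface of $S^n$ with constant principal curvatures.*

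Nothing is assumed about the multiplicities or the values of the Lie curvatures. For $g=3$ the hypothesis on Lie curvatures is empty, so we also obtain a new proof of the results of [M1] and [CJ1] quoted above. The hypothesis "compact or irreducible" cannot be dropped, since reducible examples with constant Lie curvatures exist for every $g$ [LQW].

**Corollary.** *An irreducible connected proper Dupin hypersurface with $g\geq 3$ and constant Lie curvatures has $g\in\{3,4,6\}$. Its multiplicities, in cyclic order, satisfy $m_i=m_{i+2}$, and it is not weakly reducible.*

Indeed, these Lie invariant properties hold for isoparametric hypersurfaces with $g\geq3$, by [Mü] and [DFT].

**Outline.** We first continue $M$ analytically. A curvature leaf can fail to close up only at an umbilic null normal of a focal manifold (§2), and such a normal forces reducibility (§3). If all leaves close up, then consecutive curvature spheres at any two points satisfy an inequality (§4). We apply it around a cycle of $g$ points, where it must be an equality. The equality case makes a natural rank four bundle flat, and the theorem follows (§5).

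## 2. Preliminaries

### 2.1. Legendre submanifolds

The standard material in this subsection can be found in [P] and [C1]. Let
$$V=\mathbb R^{n+1}\oplus\mathbb C,\qquad \langle (x,z),(x,z)\rangle=|x|^2-|z|^2 .$$
Let $Q$ be the quadric of null lines and $\Lambda$ the manifold of totally isotropic planes. Lie sphere transformations are induced by $O(V)$.

A *Legendre submanifold* is an immersion $L:M^{n-1}\to\Lambda$ such that derivatives of sections of $L$ lie in $L^\perp$. A line $K\subset L_p$ is a *curvature sphere* if its *principal space*
$$\{X\in T_pM: dy(X)\in L_p\}$$
is nonzero. Here $y$ is any section of $L$ such that $y(p)$ spans $K$.

A hypersurface $f:M\to S^n$ with unit normal $\xi$ and principal curvatures $\kappa_j$ gives
$$L=\operatorname{span}\{(f,1),(\xi,\mathbf i)\},\qquad K_j=\mathbb R\,(\kappa_jf+\xi,\ \kappa_j+\mathbf i),\tag{1}$$
where $\mathbf i=\sqrt{-1}$. If there is no global unit normal, we use a double cover. Every Legendre submanifold is locally of this form after a Lie sphere transformation.

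The space $T_pM$ is the direct sum of the principal spaces $E_1,\dots,E_g$, of dimensions $m_1,\dots,m_g$. If $y$ is a section of $L$ and $y(p)$ lies in no curvature sphere, then $dy$ maps $T_pM$ isomorphically onto the Euclidean space $L_p^\perp/L_p$, and the images of the $E_j$ are orthogonal. The submanifold is *proper Dupin* if $g$ is constant and each $K_j$ is constant along the leaves of the foliation $E_j$.

Beyond these basic facts, the proof of the Theorem uses two published results.

**Analyticity** [CCJ3]. Every proper Dupin hypersurface is real analytic.

**Pinkall's criterion** ([P]; [C1, Chapter 5]). A connected proper Dupin submanifold is reducible if and only if some curvature sphere map takes values in a linear subspace of codimension at least two. Equivalently, $\dim R_j\ge2$ for some $j$, where
$$R_j=\{a\in V:\langle a,K_j\rangle\equiv0\}.$$

### 2.2. Markings

From now on $M$ is connected and proper Dupin, with $g\geq3$ and constant Lie curvatures. Write $[v,w]=\det(v,w)$ on $\mathbb R^2$.

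Since the cross-ratios are constant, there are fixed vectors $v_j\in\mathbb R^2$ and local smooth families of isomorphisms $Y_p:\mathbb R^2\to L_p$ with $K_j=\mathbb R\,Y(v_j)$. We choose the numbering and signs, for $j\in\mathbb Z$, so that
$$v_{j+g}=-v_j,\qquad [v_i,v_j]>0\quad\text{if }0<j-i<g .$$
The indices of $K_j,E_j,m_j,R_j$ are read modulo $g$.

A *marking* is such a $Y$, taken up to multiplication by a positive function. As $g\ge3$, the markings at the points of $M$ form a finite covering of $M$. Passing to a component of this covering, we assume that $M$ is marked.

For $X\in E_j$, the Dupin condition gives $dY(v_j)X=\theta(X)Y(v_j)$ for some number $\theta(X)$. The linear map $v\mapsto dY(v)X-\theta(X)Y(v)$ then vanishes at $v_j$. Hence
$$dY(v)X=\theta(X)\,Y(v)+[v_j,v]\,\phi X\qquad(X\in E_j).\tag{2}$$
This defines a $1$-form $\theta$ and a bundle map $\phi:TM\to L^\perp$. By §2.1, $\phi(TM)$ is a positive definite complement of $L$ in $L^\perp$, and the spaces $\phi(E_j)$ are mutually orthogonal. For $g=4$, this is the second order frame of [CJ2].

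The bundle $W=\phi(TM)^\perp$ has signature $(2,2)$, contains $L$, and is unchanged when $Y$ is rescaled. Choose a smooth family of linear maps $Z:\mathbb R^2\to W$ with
$$\langle Z(v),Z(w)\rangle=0,\qquad \langle Z(w),Y(v)\rangle=[w,v].$$
The other possible choices are $Z+tY$, with $t$ a function.

By (2), the space $N_j=\big(K_j+dY(v_j)(TM)\big)^\perp$ is
$$N_j=\phi(E_j)\oplus L\oplus\mathbb R\,Z(v_j).\tag{3}$$
Its radical is $K_j$, and $N_j/K_j$ is Lorentzian of dimension $m_j+2$. Thus
$$S_j(p)=\{L'\in\Lambda: K_j(p)\subset L'\subset N_j(p)\}$$
is a sphere of dimension $m_j$.

### 2.3. Focal manifolds

Near $p$, the map $K_j$ is a submersion onto a small connected analytic submanifold $F\subset Q$, of dimension $r=n-1-m_j\ge2$. The bundle $N_j$ descends to $F$.

Let $y$ span $K_j$ over $F$, with $Y(v_j)$ a positive multiple of $y$. For $\nu\in N_j$, define the shape operator $A_\nu=A^j_\nu$ by
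$$\langle dy(A_\nu X),dy(X')\rangle=\langle XX'y,\nu\rangle .$$
It is linear in $\nu$, and $A_y=-I$. Multiplying $y$ by a positive function divides $A_\nu$ by that function. Put
$$\mu(\nu)=\tfrac1r\operatorname{tr}A_\nu,\qquad A_\nu^\circ=A_\nu-\mu(\nu)I,\qquad q(\nu)=\operatorname{tr}\big((A^\circ_\nu)^2\big).$$
A null vector $\nu\in N_j\setminus K_j$ is an *umbilic normal* if $q(\nu)=0$. We then also call the point $K_j+\mathbb R\nu$ of $S_j$ umbilic.

If $Y$ is scaled so that $Y(v_j)=y$, then (2) gives
$$A^j_{Y(v)}=-\frac{[v_k,v]}{[v_k,v_j]}\,I\quad\text{on }E_k\qquad(k\not\equiv j).\tag{4}$$
For $v\notin\mathbb Rv_j$, these $g-1\ge2$ eigenvalues are distinct. In particular, $L_p$ is never an umbilic point of $S_j(p)$.

The spheres $S_j$ form a bundle $BF\to F$. It is an analytic Legendre submanifold, and a neighbourhood of $p$ in $M$ is identified with an open subset of it. To compute on $BF$, choose null vectors $e_0,e_\infty$ with $\langle e_0,e_\infty\rangle=-1$ and write
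$$y=e_0+x+\tfrac12\langle x,x\rangle e_\infty,\qquad x:F\to\mathbb R^{n,1}=\{e_0,e_\infty\}^\perp .$$
Then $x$ is a spacelike immersion. We identify a normal vector $\nu$ of $x$ with $\nu+\langle x,\nu\rangle e_\infty\in N_j$. With this identification, $A_\nu$ is the usual shape operator. Along a curve $(x(t),\nu(t))$, and for any function $\lambda(t)$,
$$(\nu+\lambda y)'=\lambda'y+dy\big((\lambda-A_\nu)x'\big)+\nabla_t^\perp\nu .$$
It follows that the curvature spheres of $BF$ at $\operatorname{span}\{y,\nu\}$ are:

- $\mathbb Ry$, whose principal space is tangent to the fibre;
- $\mathbb R(\nu+\lambda y)$ for each eigenvalue $\lambda$ of $A_\nu$, whose principal space is the horizontal lift of $\ker(A_\nu-\lambda)$.

The Dupin condition says that $d\lambda$ vanishes on this horizontal lift.

By (4), there is a fixed $w\in\mathbb R^2$ such that $A_{Y(w)}$ is traceless and of norm one. Call its eigenvalues $c_k$; they are distinct constants. Let $\mathcal C\to F$ be the bundle of nonzero null normals with the time orientation of $Y(w)$. It is a connected analytic manifold. On the open subset of $\mathcal C$ corresponding to $M$,
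$$\det(t-A_\nu^\circ)=\prod_{k\not\equiv j}(t-c_k\sqrt q)^{m_k},\qquad Y(v_j)=y,\qquad Y(w)=\frac{\nu+\mu y}{\sqrt q}.\tag{5}$$
When the eigenvalues are $\mu+c_k\sqrt q$ with $q>0$, the Dupin condition is equivalent to
$$A^\circ_\nu\,\nabla q+2q\,\nabla\mu=0,\tag{6}$$
where $\nabla$ denotes the horizontal gradient. To see this, pair (6) with each eigenvector of $A_\nu$.

By analyticity, (6) holds on all of $\mathcal C$. Since it is odd in $\nu$, it holds for all null normals. Likewise, the first identity in (5) holds on the whole component of $\{q>0\}$ containing the given open subset. The corresponding open subset of $BF$ is therefore proper Dupin with the same Lie curvatures, and (5) extends the marking to it.

### 2.4. Analytic continuation

Consider the space of germs of marked analytic proper Dupin submanifolds of $\Lambda$, with the given $v_j$ and $m_j$, in the sheaf topology. It is Hausdorff by the identity theorem. Let $\widehat M$ be the component containing the germs of $M$.

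Then $\widehat M$ is a connected marked analytic proper Dupin submanifold, and $M\to\widehat M$ is a local diffeomorphism commuting with $L$. By analyticity, each $R_j$ can be computed on any nonempty open subset of $\widehat M$. From now on we work on $\widehat M$.

**Lemma 1.** *The map $L$ sends the $E_j$-leaf through $p$ diffeomorphically onto the component $\Omega$ of $L_p$ in the set of nonumbilic points of $S_j(p)$. If $M$ is compact, then $\widehat M$ has no umbilic normals.*

*Proof.* The germ of the focal manifold is locally constant, hence constant, along the leaf. So $L$ maps the leaf into $\Omega$, and it is a local diffeomorphism. By §2.3, taking germs of $BF$ gives a continuous section of this map through $p$. The image of the section is open and closed in the leaf, which proves the first statement.

If $M$ is compact, its image in $\widehat M$ is open and closed, so $\widehat M$ is compact. The leaves are then complete in a metric induced from $\Lambda$. A local isometry from a complete manifold to the connected manifold $S_j(p)$ is onto. So no point of $S_j(p)$ is umbilic. ∎

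If there are no umbilic normals, then each $L'\in S_j(p)$ determines one point of the $E_j$-leaf through $p$. This point depends smoothly on $(p,L')$, because it is given locally by the map $BF\to\widehat M$.

## 3. Umbilic normals force reducibility

**Proposition 2.** *If $\dim R_j\le1$ for all $j$, then $\widehat M$ has no umbilic normals.*

The first step is an instance of the Morse–Bott property of distance functions. That property is due to Ozawa [O] for taut submanifolds and to Wiesendorf [W] in the local Dupin setting. We give a direct proof of the case we need.

**Lemma 3.** *If $a\in N_j(p)\setminus K_j(p)$ is null and $A_a=0$, then $a\in R_j$.*

*Proof.* In §2.3 choose $e_0\in K_j(p)$ and $e_\infty\perp a$. Then $a\in\mathbb R^{n,1}$. The analytic function $f=\langle a,y\rangle=\langle a,x\rangle$ on $F$ vanishes to order at least three at the base point.

Suppose that $f\not\equiv0$. Take analytic coordinates $u$ centred at the base point and orthonormal there. Let $P\ne0$ be the lowest homogeneous term of $f$, of degree $d\ge3$, and put $H=D^2P$.

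The normal component $a^\perp$ of $a$ satisfies
$$A_{a^\perp}=\operatorname{Hess}f,\qquad \nabla^\perp a^\perp=O(|u|^{d-1}),\qquad \langle a^\perp,a^\perp\rangle=-|\nabla f|^2=O(|u|^{2d-2}).$$
Choose an analytic null normal field $b$ with $\langle a^\perp,b\rangle\neq0$. Then
$$\nu=a^\perp-\frac{\langle a^\perp,a^\perp\rangle}{2\langle a^\perp,b\rangle}\,b$$
is a null normal field. We have $A_\nu=H+O(|u|^{d-1})$, and the horizontal derivative of $A$ at $\nu$ is
$$\nabla_X(A_\nu)-A_{\nabla_X^\perp\nu}=\partial_XH+O(|u|^{d-2}).$$
The terms of degree $3d-7$ in (6) therefore give the polynomial identity
$$H^\circ\,\nabla|H^\circ|^2+\tfrac2r\,|H^\circ|^2\,\nabla\operatorname{tr}H=0\quad\text{on }\mathbb R^r.\tag{7}$$

Replacing $a$ by $-a$ if necessary, assume that $P$ has maximum $c>0$ on the unit sphere, attained at $u$. At this point $Hu=\lambda u$ with $\lambda=d(d-1)c$, while $H\le dc$ on $u^\perp$. Since $r\ge2$, it follows that $H^\circ\ne0$. Pairing (7) with $u$ and using Euler's identity gives
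$$2(d-2)\,\lambda\,|H^\circ|^2=0,$$
a contradiction. ∎

*Proof of Proposition 2.* Every $a\in R_j$ lies in $N_j$ and satisfies $A^j_a=0$ everywhere. Call the index $j$ *singular* if $R_j$ is a null line.

If $\nu$ is an umbilic normal, Lemma 3 applies to $\nu+\mu(\nu)y$. Hence a nonsingular index has no umbilic normals. Also, if $R_j=\mathbb Ra$ is null and $a\notin K_j(p)$, then $K_j(p)+\mathbb Ra$ is the only umbilic point of $S_j(p)$. We must show that no index is singular.

Suppose that $i$ is singular, with $R_i=\mathbb Ra$.

*Step 1: the neighbouring focal manifolds.* Let $j=i\pm1$. The function $\langle a,Y(v_j)\rangle$ cannot vanish on an open set. If it did, we would have $a\perp L$ there, and differentiation would give $a\in L$. The constant line $\mathbb Ra$ would then be a curvature sphere of multiplicity $n-1$.

Consider an $E_j$-leaf on which $\langle a,K_j\rangle\ne0$, and scale $Y$ so that $Y(v_j)$ is constant on it. The fixed space $N_j'=N_j\cap a^\perp$ is a Lorentzian complement of $K_j$ in $N_j$. Along the leaf, $Y(v_i)$ is a null vector of $N_j'$. Its positive multiples fill an open subset of one nappe of the null cone.

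By (4), the eigenvalues of $A^j_{Y(v_i)}$ are constant. One of them is zero. The others are negative, because $i$ and $j$ are adjacent. Thus the linear form $\ell_j(\nu)=\operatorname{tr}A^j_\nu$ on $N'_j$ has the following properties.

**(a)** The value $\ell_j(Y(v_i))$ is a negative constant along the leaf.

**(b)** There is a constant $c>0$ with $q=c\,\ell_j^2$ on the null cone of $N_j'$. Indeed, this holds on an open subset of the cone, and hence on all of it.

**(c)** If $j$ is nonsingular, then $A^j_\nu\le0$ and $\ell_j(\nu)<0$ for every null $\nu\in N_j'$ with $\langle \nu,Y(v_i)\rangle<0$. Indeed, by Lemma 1 the positive multiples of $Y(v_i)$ then fill the whole nappe.

*Step 2: the indices $j=i\pm1$ are nonsingular.* Suppose that $R_j=\mathbb Rb$ with $b$ null. Work on an open set where $\langle a,K_j\rangle\ne0$ and $b\notin K_j$.

By (b), the kernel of $\ell_j$ in $N_j'\cong N_j/K_j$ contains exactly one null line, namely that of $b$. So $\ell_j$ is proportional to $\langle b,\cdot\rangle$, and $q(\nu)=c'\langle b,\nu\rangle^2$ for null $\nu\in N_j$. Any $\nu\in N_j$ with $\langle b,\nu\rangle\ne0$ becomes null after adding a multiple of $b$, and this changes neither side of the identity. Therefore the identity holds on all of $N_j$, and $A^\circ$ vanishes on $N_j\cap b^\perp$.

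It follows that
$$U=\{\nu\in N_j\cap b^\perp:A_\nu=0\}$$
is a bundle of rank $m_j+1\geq2$ over the focal manifold, with $N_j\cap b^\perp=U\oplus\mathbb Ry$. If $\nu$ is a section of $U$, then $d\nu$ takes values in $N_j\cap b^\perp$. Write $d\nu\equiv\omega\,y \pmod U$. Differentiating gives $\omega\wedge dy\equiv0\pmod{N_j}$. Since $r\ge2$, we get $\omega=0$.

Thus $U$ is a constant subspace, and so $U\subset R_j$. This contradicts $\dim R_j\le1$.

*Step 3: a point at which $a\in W$.* Take an $E_i$-leaf with $a\notin K_i$, and scale $Y$ so that $Y(v_i)$ is constant on it. By Lemma 1 the leaf is $S_i\setminus\{K_i+\mathbb Ra\}$. We identify it with the affine space
$$\{\nu\in N_i:\langle\nu,a\rangle=1\}/(K_i+\mathbb Ra).$$
On this space $q$ is the squared norm of an affine map, so it attains its minimum at some point $p$.

By (4), this function is a constant multiple of $\langle a,Y(v_{i+1})\rangle^{-2}$. Hence $\langle a,Y(v_{i+1})\rangle$, which is nonzero on the leaf, is critical along the leaf at $p$. By (2), $a\perp\phi(E_i)$ at $p$.

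Now (3) gives $a=\kappa Z(v_i)+Y(v)$ with $\kappa\neq0$. As $a$ is null, $v\in\mathbb Rv_i$. Rescaling $a$ and replacing $Z$ by some $Z+tY$, we may assume that
$$a=Z(v_i)\quad\text{at }p.$$
In particular $\langle a,K_{i\pm1}(p)\rangle\ne0$. So (a) and (c) apply to both neighbouring leaves through $p$.

*Step 4: the contradiction.* Put $k=i-1$ and $j=i+1$. Rescale $Y$, without changing $Y_p$, so that $Y(v_k)$ is constant on the $E_k$-leaf through $p$. Then $\theta=0$ on this leaf.

Let $X$ be a local vector field on the leaf such that $e=\phi X$ has length one, and let $\eta=de(X)$ at $p$. Since $e$ is a multiple of $dY(v_i)X$, it takes values in the fixed space $N_k'$. At $p$ this space is
$$N_k'=\phi(E_k)\oplus\operatorname{span}\{Y(v_i),Z(v_k)\}.$$
Differentiating $\langle e,Y(v_i)\rangle=0$ gives $\langle\eta,Y(v_i)\rangle=-[v_k,v_i]$. Hence, for some $s\in\mathbb R$,
$$\eta\equiv s\,Y(v_i)-Z(v_k)\pmod{\phi(E_k)}.$$
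By (a) and (2), $\ell_k$ vanishes on $\phi(E_k)$ at every point of the leaf. So $\ell_k(\eta)=0$, that is,
$$s\,\ell_k(Y(v_i))+\ell_k(-Z(v_k))=0 .$$
Both values of $\ell_k$ are negative, by (a) and (c). Therefore $s<0$.

On the other hand, $Z(v_j)\in N_j'$ is null and $\langle Z(v_j),Y(v_i)\rangle=[v_j,v_i]<0$. So $A^j_{Z(v_j)}\le0$ by (c). But (2) gives
$$\langle XX\,Y(v_j),Z(v_j)\rangle=[v_k,v_j]\,\langle\eta,Z(v_j)\rangle=s\,[v_{i-1},v_{i+1}]\,[v_{i+1},v_i]>0 .$$
This is a contradiction. ∎

## 4. An inequality for consecutive curvature spheres

**Proposition 4.** *If $\widehat M$ has no umbilic normals, then*
$$\langle Y_p(v_i),\,Y_{p'}(v_{i+1})\rangle\le0\qquad\text{for all }p,p'\in\widehat M\text{ and }i\in\mathbb Z.\tag{8}$$

The proof uses iterated sphere bundles of Bott–Samelson type, which Thorbergsson [T] used to prove tautness. We do not need to know in advance that $\widehat M$ is compact.

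*Proof.* Each $L_p$ consists of the multiples of $(\gamma_p(t),e^{\mathbf it})$, $t\in\mathbb R$, for a unit speed great circle $\gamma_p$ in $S^n$. Conjugating $\mathbb C$ if necessary, we may assume that the $\mathbb C$-component of $Y$ preserves orientation.

Write $Y(v_j)$ as a positive multiple of $(x_j,e^{\mathbf i\tau_j})$. Pass to the connected covering $\widetilde M$ of $\widehat M$ obtained by lifting $\tau_1$ to $\mathbb R$. On it we may lift all the $\tau_j$, with
$$\tau_j<\tau_{j+1},\qquad\tau_{j+g}=\tau_j+\pi,\qquad x_j(p)=\gamma_p(\tau_j(p)).$$
The functions $x_j$ and $\tau_j$ are constant along $E_j$. In particular, the leaves lift diffeomorphically to $\widetilde M$.

Fix $p\in\widetilde M$. Let $G$ be the set of sequences $(p_1,\dots,p_g)$ in which $p_j$ lies on the $E_j$-leaf through $p_{j-1}$, where $p_0=p$. By §2.4, $G$ is an iterated sphere bundle. It is a closed manifold of dimension $\sum m_j=n-1$, and the endpoint map $\varepsilon:G\to\widetilde M$, $(p_1,\dots,p_g)\mapsto p_g$, is smooth.

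Given such a sequence, consider the arcs
$$\gamma_{p_j}\big|_{[\tau_j(p_j),\,\tau_{j+1}(p_j)]},\qquad 1\le j\le g-1.$$
They fit together to form a unit speed path from $x_1(p)$ to $x_g(p_g)$, with parameter interval $[\tau_1(p),\tau_g(p_g)]$. Hence
$$\operatorname{dist}\big(x_1(p),x_g(p_g)\big)\le\tau_g(p_g)-\tau_1(p).\tag{9}$$

If $p_g=p$, then equality holds in (9) and both sides are less than $\pi$. The path is then the unique minimizing geodesic, which is an arc of $\gamma_p$. So $L_{p_j}=L_p$ for all $j$. Lemma 1 now gives $p_1=p$, then $p_2=p$, and so on.

Thus $\varepsilon^{-1}(p)$ consists only of the constant sequence. At this sequence the image of $d\varepsilon$ contains every $E_j(p)$, so $p$ is a regular value. Therefore $\varepsilon$ has degree one modulo $2$, and it is onto.

Consequently (9) holds with $p_g$ replaced by any $p'$. Since $x_g=-x_0$ and $\tau_g=\tau_0+\pi$, it reads
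$$\tau_1(p)-\tau_0(p')\le\operatorname{dist}\big(x_1(p),x_0(p')\big).$$
Put $\delta=\tau_1-\tau_0=\operatorname{dist}(x_0,x_1)$. Exchanging $p$ and $p'$ and using the triangle inequality, we also get
$$\tau_0(p')-\tau_1(p)\le\operatorname{dist}\big(x_1(p'),x_0(p)\big)-\delta(p)-\delta(p')\le\operatorname{dist}\big(x_1(p),x_0(p')\big).$$
Together these give $x_1(p)\cdot x_0(p')\le\cos(\tau_1(p)-\tau_0(p'))$, which is (8) for $i=0$. Shifting the indices gives the other cases. ∎

## 5. Proof of the Theorem

If $M$ is compact, then $\widehat M$ has no umbilic normals by Lemma 1. If $M$ is irreducible, the same holds by Pinkall's criterion and Proposition 2. In both cases the leaves are spheres and (8) holds.

### 5.1. A cycle of inequalities

By (3), the plane $\operatorname{span}\{Y_p(v_i),Z_p(v_i)\}$ belongs to $S_i(p)$. It does not depend on the choice of $Z$. Let $\sigma_i(p)$ be the corresponding point of the $E_i$-leaf through $p$. The maps $\sigma_i:\widehat M\to\widehat M$ are smooth, and $\sigma_{i+g}=\sigma_i$. Configurations of this kind, lying on a common normal circle, were studied in the compact case by Miyaoka [M2, M3].

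Below, $Y$ and $Z$ without a subscript are evaluated at $p$. For some $\kappa\neq0$ we have
$$Y_{\sigma_i(p)}(v)\equiv\kappa\,[v_i,v]\,Z(v_i)\pmod{\mathbb R\,Y(v_i)} .$$
By (8),
$$0\geq\langle Y_{\sigma_i(p)}(v_{i+1}),Y(v_{i+2})\rangle=\kappa\,[v_i,v_{i+1}]\,[v_i,v_{i+2}],$$
so $\kappa<0$. Hence, for $1\le k\le g-1$, the vector $Y_{\sigma_i(p)}(v_{i+k})$ is a negative multiple of
$$Z(v_i)+t_{i,k}\,Y(v_i).$$
Here the $t_{i,k}$ are smooth functions of $p$. They are distinct for fixed $i$, and $t_{i+g,k}=t_{i,k}$.

Now apply (8) to $Y_{\sigma_i(p)}(v_{i+k})$ and $Y_{\sigma_{i+1}(p)}(v_{i+k+1})$. This gives
$$0\ge\big\langle Z(v_i)+t_{i,k}Y(v_i),\ Z(v_{i+1})+t_{i+1,k}Y(v_{i+1})\big\rangle=(t_{i+1,k}-t_{i,k})\,[v_i,v_{i+1}].$$
Therefore
$$t_{1,k}\ge t_{2,k}\ge\dots\ge t_{g+1,k}=t_{1,k}.$$
So $t_{i,k}=t_k$ is independent of $i$. Put $Z_k=Z+t_kY$.

### 5.2. The bundle $W$ is flat

Fix $p$. By (8), the function
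$$p'\longmapsto\big\langle Y_{p'}(v_{i+k}),\ Z_k(v_{i+1})|_p\big\rangle$$
is nonnegative, and by §5.1 it vanishes at $\sigma_i(p)$. Its differential therefore vanishes there too. This says that $Z_k(v_{i+1})|_p\in N_{i+k}(\sigma_i(p))$.

Since $Z_k(v_i)$ spans $K_{i+k}\circ\sigma_i$, we obtain $\langle dZ_k(v_i),Z_k(v_{i+1})\rangle=0$. The expression $\langle dZ_k(v),Z_k(w)\rangle$ is skew in $v$ and $w$, because $Z_k$ has isotropic image. Hence
$$\langle dZ_k(v),Z_k(w)\rangle=0\qquad\text{for all }v,w,k.\tag{10}$$

We now choose $Z=Z_1$, so that $t_1=0$. Replacing $(Y,Z)$ by $(cY,c^{-1}Z)$ replaces $t_k$ by $c^{-2}t_k$. Since $g\ge3$, the function $t_2$ exists and is nowhere zero, so we can arrange $t_2=\pm1$.

By (2),
$$\langle dY(v),Z(w)\rangle=\langle dZ(v),Y(w)\rangle=[w,v]\,\theta .$$
Together with (10) for $k=1$, this turns (10) into
$$dt_k+2t_k\theta=0 .$$
The case $k=2$ gives $\theta=0$, and then every $t_k$ is constant. We conclude that
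$$dY(v)\text{ and }dZ(v)\text{ take values in }W^\perp=\phi(TM).\tag{11}$$
This step parallels Ribaucour's classical theorem that a circle congruence with three orthogonal surfaces is a cyclic system. Compare the role of cyclic systems in [DFT].

### 5.3. The weights

Let $\zeta$ and $\zeta'$ be sections of the form $Y(v)+Z(w)$, with $v,w$ constant. By (11), $\langle d\zeta,\zeta'\rangle=0$. Exterior differentiation shows that $\langle d\zeta(X),d\zeta'(X')\rangle$ is symmetric in $X$ and $X'$. In particular, for $X\in E_i$ and $X'\in E_j$,
$$[v_i,v]\,\langle\phi X,dZ(w)X'\rangle=[v_j,v]\,\langle\phi X',dZ(w)X\rangle\qquad\text{for all }v.$$
So the operators $\phi^{-1}dZ(w)$ preserve each $E_i$ and are symmetric for the metric $\langle\phi\,\cdot,\phi\,\cdot\rangle$. Taking $\zeta=Z(v)$ and $\zeta'=Z(w)$ shows that they commute.

Hence, at each point, $E_i$ has a basis of vectors $X$ satisfying
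$$dZ(w)X=\beta(w)\,\phi X\qquad\text{for all }w,$$
where $\beta$ is a linear form on $\mathbb R^2$ depending on $X$. We call these forms the *weights* of $E_i$.

Let $j\not\equiv i$. Such an $X$ is an eigenvector of $A^j_{Z(v_j)}$, with eigenvalue $-\beta(v_j)/[v_i,v_j]$. By §2.3, the eigenvalues $\lambda$ of this operator correspond to the curvature spheres $\mathbb R(Z(v_j)+\lambda Y(v_j))$ at $\sigma_j(p)$. Therefore
$$-\frac{\beta(v_j)}{[v_i,v_j]}\in\{t_1,\dots,t_{g-1}\}\qquad(j\not\equiv i).\tag{12}$$
Since $g\ge3$, all weights lie in a fixed finite set. By continuity, the eigenvalues $\beta(v_i)$ of $\phi^{-1}dZ(v_i)$ on $E_i$ are constant on $\widehat M$.

*Claim: every weight $\beta$ of $E_i$ satisfies $\beta(v_i)>0$.*

It suffices to check this at one point. Take an $E_i$-leaf, a vector $u\in\mathbb R^2$ with $[v_i,u]=1$, and a timelike vector $c$ in the space $N_i$ of this leaf. The function $h=\langle c,Y(u)\rangle$ has no zeros on the leaf, so we may assume that $h>0$.

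The leaf is compact, so $h$ attains a maximum $h_0$ on it. At the maximum point $c\perp\phi(E_i)$, and (3) gives
$$c=h_0Z(v_i)-\kappa\,Y(u)+\kappa'\,Y(v_i)$$
for some numbers $\kappa,\kappa'$. Since $-2h_0\kappa=\langle c,c\rangle<0$, we have $\kappa>0$. For $X\in E_i$ of weight $\beta$, equation (11) gives at this point
$$0\ge XXh=\langle X(\phi X),c\rangle=-\big(h_0\,\beta(v_i)-\kappa\big)\,|\phi X|^2 .$$
Hence $\beta(v_i)\ge\kappa/h_0>0$, which proves the claim.

### 5.4. A constant timelike plane

For a weight $\beta$ of $E_i$, consider
$$\psi:\mathbb P(\mathbb R^2)\to\mathbb R\cup\{\infty\},\qquad\psi(v)=-\frac{\beta(v)}{[v_i,v]} .$$
By the claim, $\psi$ is a projective isomorphism, and it increases strictly as $v$ turns counterclockwise from $v_i$ to $-v_i$. By (12), it sends $v_{i+k}$ to the $k$-th smallest of $t_1,\dots,t_{g-1}$. It sends $v_i$ to $\infty$.

These values determine $\psi$, and hence $\beta$. So $E_i$ has a single weight $\beta_i$, which is constant on $\widehat M$. Let $\psi_i$ be the corresponding projective map.

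The map $T=\psi_{i+1}^{-1}\psi_i$ sends $\mathbb Rv_j$ to $\mathbb Rv_{j+1}$ for every $j$. Since $g\geq3$, it is independent of $i$ and has order $g$. A real projective map of finite order at least three is elliptic. After a unimodular change of basis in $\mathbb R^2$, we may therefore assume that $T$ is induced by a rotation.

Let $C$ be the unique linear map of $\mathbb R^2$ that commutes with rotations and satisfies $\beta_1(v)=[v_1,Cv]$. From $\psi_i=\psi_1T^{1-i}$ we get
$$\beta_i(v)=[v_i,Cv]\qquad\text{for every }i .$$
By (2) and $\theta=0$, the vectors
$$\Pi(w)=Z(w)-Y(Cw)$$
have zero derivative along every $E_i$. They are therefore constant on $\widehat M$. Moreover,
$$\langle\Pi(w),\Pi(w)\rangle=-2[w,Cw],\qquad\langle\Pi(w),Y(v)\rangle=[w,v].\tag{13}$$
The quadratic form $[w,Cw]$ is rotation invariant, and it is positive at $v_1$ by the claim. So $\Pi(\mathbb R^2)$ is a negative definite plane.

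We finish as in Cecil's criterion for Lie equivalence to an isoparametric hypersurface [C1]. Apply an element of $O(V)$ taking $\Pi(\mathbb R^2)$ to the summand $\mathbb C$. By (13), the $\mathbb C$-component of each $Y(v_j)$ is then constant. After a rotation of $\mathbb C$, none of these components is real.

Write $L=\operatorname{span}\{(f,1),(\xi,\mathbf i)\}$. The line $\mathbb R(f,1)$ is never a curvature sphere, so $f$ is an immersion into $S^n$, with unit normal $\xi$. By (1), its principal curvatures are constant. This holds on $\widehat M$, and hence on $M$. ∎
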